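# Coalescence of geodesics and absence of bigeodesics in geometric random graphs with long edges and scale-free degree distribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study shortest paths in the soft and hard Boolean model and in continuum long-range percolation on $\mathbb R^d$, in the phase where the chemical distance grows linearly. Let $\ell^{-\alpha}$ be the density of vertices that send out an edge longer than $\ell$. We assume $d<\alpha<(3d+1)/2$ and a local uniqueness condition that holds in the standard examples at high density. In every dimension $d\ge2$ we prove that geodesic rays with a given direction coalesce and that there is no doubly infinite geodesic. It follows that the difference of the chemical distances from two vertices to a remote third vertex converges. As far as we know, neither statement had been proved for any first passage percolation model in dimension three or higher.

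## 1. Introduction

### 1.1 Background

The chemical distance of two vertices in a geometric random graph is the number of edges on a shortest path between them. Its size is governed by the long edges. Gracar, Grauer and Mörters [14] considered graphs with degree exponent $1+1/\gamma$ and connection probabilities decaying like $|x-y|^{-\delta d}$. They showed that distances are doubly logarithmic for $\gamma>\delta/(\delta+1)$, and that this fails for $\gamma<\delta/(\delta+1)$. In long-range percolation distances are polylogarithmic for $1<\delta<2$ [11] and linear for $\delta>2$ [9, 10]. Lüchtrath [25] extended the linear lower bound to the soft Boolean model with $\delta>2$ and $\gamma<1-1/\delta$.

The present paper is about the shortest paths themselves in this linear phase. Here the graph is a model of first passage percolation, and two classical problems of that subject apply. Furstenberg asked whether there are doubly infinite geodesics, or *bigeodesics* [20]. The second problem, going back to Newman [26], is whether infinite geodesics with a common direction coalesce.

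Much is known in the plane. Coalescence and the absence of bigeodesics in fixed directions were studied in [1, 12, 18, 23]. Bigeodesics were excluded in exponential last passage percolation in [6, 7], and a recent preprint [27] excludes them in planar first passage percolation with nonatomic weights. These works use planarity. In higher dimensions Howard and Newman [18] constructed directed rays in Euclidean first passage percolation. Alexander [3] excluded bigeodesics and studied coalescence under unverified hypotheses on the fluctuations and the limit shape. For graph distances there is the additional difficulty of ties. Bernoulli percolation above the threshold for oriented percolation, for example, does have bigeodesics.

We solve both problems, in all dimensions, for graphs whose long edges are sufficiently frequent. In the linear phase long edges no longer change the order of the distance, but they still decide where geodesics go. At every scale a single long edge has a positive chance of capturing all rays with a given direction, which gives coalescence. Moreover, every long geodesic has to use a long edge, and there are too few of these to support a bigeodesic.

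### 1.2 Framework

Fix $d\ge2$. The vertices of the graph $\mathscr G$ are the points $\mathbf x=(x,t)$ of a unit intensity Poisson process on $\mathbb R^d\times(0,1)$, with location $x$ and mark $t$. Each pair $\mathbf x=(x,t)$, $\mathbf y=(y,s)$ carries an independent uniform variable, and is joined by an edge if this variable is at most $p(|x-y|,t,s)$. The function $p$ is measurable and symmetric in the marks. Let $\varphi(r)=1\wedge r^{-\delta}$, read as $1_{[0,1]}(r)$ if $\delta=\infty$.

**Assumption 1.1.** There are $\gamma\in[0,1)$, $\delta\in(1,\infty]$ and $0<c_0\le1\le C_0$ such that
$$c_0\,\varphi(t^\gamma r^d/c_0)\le p(r,t,s)\le C_0\,\varphi(t^\gamma r^d/C_0)\qquad\text{for }t\le s .$$
We require $\gamma\delta\neq1$, and $\gamma>0$ if $\delta=\infty$.

An edge is *owned* by its endpoint with the smaller mark, as for the downward edges of [19]. An *$\ell$-hub* is a vertex that owns an edge longer than $\ell$. The expected number of such edges owned by a vertex with mark $t$ is at most
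$$\Lambda_\ell(t)=\int_{|y|>\ell}C_0\,\varphi(t^\gamma|y|^d/C_0)\,dy.$$
Direct integration gives, for $\ell\ge1$,
$$\int_0^1 1\wedge\Lambda_\ell(t)\,dt\le C\ell^{-\alpha},\qquad\text{where }\ \alpha=\frac{d(\delta-1)}{1\vee\gamma\delta},\tag{1.1}$$
and $\alpha=d/\gamma$ if $\delta=\infty$. The linear phase of [25] is $\alpha>d$.

Our second assumption is the usual local uniqueness form of supercriticality.

**Assumption 1.2.** There is a connection function $p_0\le p$, vanishing for large $r$, whose graph $\mathscr G_0\subset\mathscr G$ has the following property with probability tending to one as $M\to\infty$. It contains a path of diameter at least $M$ in $[-M,M]^d$, and any two of its paths of diameter at least $M$ in $[-3M,3M]^d$ are connected by $\mathscr G_0$ inside that box.

By Penrose and Pisztora [28], this holds whenever $p=1$ for $r\le r_0$ and $r_0$ exceeds the critical radius $r_c$ of the Gilbert graph.

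### 1.3 Statement of the main results

Write $\mathrm d$ for the graph distance. A *geodesic* is a path all of whose finite subpaths are shortest paths. A one-sided infinite geodesic is a *ray*, and a two-sided one is a *bigeodesic*. A ray $(\mathbf x_k)$ has *direction* $e$ if $x_k/|x_k|\to e$.

In both theorems we suppose that Assumptions 1.1 and 1.2 hold and that
$$d<\alpha<\frac{3d+1}{2}.\tag{1.2}$$
Then $\mathscr G$ has a unique infinite component $\mathcal C_\infty$; see Section 2.2.

**Theorem 1.1.**

(a) Almost surely every ray has a direction, and from every vertex of $\mathcal C_\infty$ there is a ray in every direction.

(b) Fix a unit vector $e$. Almost surely, for every finite set of vertices, infinitely many vertices lie on **all** rays with direction $e$ that start in this set.

(c) Fix a unit vector $e$. Almost surely, for all $\mathbf x,\mathbf y\in\mathcal C_\infty$, the difference $\mathrm d(\mathbf x,\mathbf z)-\mathrm d(\mathbf y,\mathbf z)$ converges as $\mathbf z\in\mathcal C_\infty$ tends to infinity with $z/|z|\to e$.

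**Theorem 1.2.** Almost surely $\mathscr G$ contains **no bigeodesic**.

**Remarks.**

- Theorem 1.2 concerns all directions simultaneously. Neither theorem involves a rule for breaking ties.
- Geodesics between given vertices need not be unique, so (b) is the natural form of coalescence. The limit in (c) is the Busemann function in direction $e$.
- We do not treat $\alpha\ge(3d+1)/2$. We also do not prove that Assumption 1.2 holds in the entire supercritical phase.

### 1.4 Examples

**1.4.1 The soft Boolean model.** Give $(x,t)$ the radius $R_x=r_0t^{-\gamma/d}$. Join two vertices if $|x-y|\le X(x,y)(R_x+R_y)$, where the $X(x,y)\ge1$ are i.i.d. with $\mathbb P(X>r)\asymp r^{-\delta d}$. Assumption 1.2 holds if $2r_0>r_c$. Condition (1.2) reads
$$2<\delta<\tfrac{5d+1}{2d}\ \ \text{ if }\gamma\delta<1,\qquad \tfrac{2d}{3d+1}\big(1-\tfrac1\delta\big)<\gamma<1-\tfrac1\delta\ \ \text{ if }\gamma\delta>1 .$$

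**1.4.2 The hard Boolean model and Hirsch's scale-free Gilbert graph.** Take $X=1$, or join vertices if $|x-y|\le R_x\vee R_y$ as in [17]. For $r_0>r_c$ the theorems apply when $2d/(3d+1)<\gamma<1$. This includes all degree exponents in $(2,5/2]$, in every dimension.

**1.4.3 Long-range percolation.** Take $p=1\wedge(r_0/r)^{\delta d}$ with $r_0>r_c$. The theorems apply when $2<\delta<(5d+1)/(2d)$.

## 2. Bounds on the fluctuations of the chemical distance

From now on the assumptions of the theorems are in force. Constants $c,C>0$ depend only on the model, unless stated otherwise, and may change from line to line. Paths are self-avoiding, and $|\pi|$ is the number of edges of $\pi$. We use Mecke's formula [22] freely. Put
$$\chi=\frac{d+1}{2\alpha-d+1},\qquad \xi=\frac{1+\chi}2,\qquad q=\alpha-\frac{d-1}2=\frac{d+1}{2\chi}.$$
By (1.2) we have $\frac12<\chi<1$ and $\frac32<q<\alpha<2d$. We also note that
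$$\alpha\chi=1+(d-1)\xi,\qquad (1-\chi)q=\alpha-d .\tag{2.1}$$

An edge with length in $(\ell,2\ell]$ has an $\ell$-hub as an endpoint. Summing (1.1) over dyadic lengths therefore gives, for $1\le\ell\le\rho\le n$ and any cylinder of length $n$ and radius $\rho$,
$$\mathbb P(\text{an edge longer than $\ell$ has an endpoint in the cylinder})\le Cn\rho^{d-1}\ell^{-\alpha}.\tag{2.2}$$

The aim of this section is the following estimate.

**Proposition 2.1.** There is $\mu\in(0,\infty)$ such that the following holds. Let $n=|x|$ be large, $1\le\lambda\le cn^{1-\chi}$ and $\rho=\sqrt\lambda\,n^\xi$. Then, with probability at least $1-C\lambda^{-q}$:

(i) no edge longer than $\lambda n^\chi$ has an endpoint within distance $2\rho$ of the segment $[0,3x]$, and no edge longer than $n$ has an endpoint in $B(0,3n)$;

(ii) $\big|\mathrm d(\mathbf a,\mathbf b)-\mu|a-b|\big|\le C\lambda n^\chi$ for all $\mathbf a,\mathbf b\in\mathcal C_\infty$ with $a\in B(0,\rho)$ and $b\in B(x,\rho)$.

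### 2.1 Outline of the proof

The exponents $\chi,\xi$ are those predicted by Zhang [30] and Krug [21] for growth in heavy-tailed noise; see [13, 16] for directed models with heavier tails. By (2.1), the longest edge in a cylinder of length $n$ and radius $n^\xi$ has length of order $n^\chi$. This is also the cost of a detour to reach it. For coalescence we need an upper bound of exactly this order, without logarithmic losses.

Following Talagrand [29], we compare two configurations by repairing a short path of one inside the other. This bounds fluctuations in terms of the squared edge lengths of the path. Applying the same comparison to a path cut at its edges of length about $\ell$ bounds the number of these edges. The two bounds can be combined because $\frac12<\chi<1$.

We then compare the mean distance with $\mu n$. Such comparisons go back to Alexander [2], and bounds without logarithmic losses are known for light-tailed rotation invariant models [5, 8].

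### 2.2 Regular configurations

The two lemmas of this subsection are proved in the appendix.

**Lemma 2.1.** Almost surely $\mathscr G_0$ has a unique infinite component $\mathcal B$. Outside an event whose probability decays faster than any power of $r$:

(i) $\mathcal B$ meets $B(0,r)$, and contains every path of $\mathscr G_0$ of diameter at least $r$ that meets $B(0,r)$;

(ii) any two vertices of $\mathcal B$ in $B(0,r)$ are at graph distance at most $Cr$.

Moreover, with probability at least $\frac12$ the half-space $\{y_1>0\}$ contains an infinite path of $\mathscr G_0$ starting in $B(0,C)$.

Let $y^*$ be the vertex of $\mathcal B$ closest to $y\in\mathbb R^d$, with ties broken by marks, and put $D(y,z)=\mathrm d(y^*,z^*)$. This is a pseudometric whose law is invariant under isometries. By Lemma 2.1, for every $k\ge1$,
$$\Big\|\sup_{y,z\in B(0,r)}D(y,z)\Big\|_k\le C_k(1+r).\tag{2.3}$$
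Hence $m(r)=\mathbb ED(0,re_1)$ is subadditive, and continuous by dominated convergence. So $m(r)=\mu r+g(r)$, where $g\ge0$ is subadditive and $g(r)=o(r)$.

To see that $\mu>0$ we use [25, Theorem 1]. It applies to translation invariant, locally finite graphs that are independent on disjoint regions, provided a box of side $r$ contains an edge longer than $\ell$ with probability at most $Cr^d\ell^{-\alpha}$ for some $\alpha>d$. It gives $c>0$ such that, for each fixed box, with probability tending to one as $r\to\infty$, we have $\mathrm d(\mathbf y,\mathbf z)\ge c|y-z|$ for all $y$ in the box and all $|z|\ge r$.

Put $\beta=1/\chi-1\in(0,1)$ and $\beta'=(1+\beta)/2$, so that $\chi(1+\beta')>1$. For large $n$ define
$$\kappa=n^\eta,\qquad\sigma=\kappa^{1+\epsilon_0},\qquad\tau=\sigma^{d+1},\qquad V=[-n^{b_0},n^{b_0}]^d,\qquad b_0=\tfrac{3\alpha}{\alpha-d}.$$
The small constant $\epsilon_0$ is chosen in the appendix. We take $\eta>0$ so small that
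$$\tau^4n\le n^{\chi(1+\beta')}.\tag{2.4}$$

Partition $\mathbb R^d$ into cubes of side $\sigma$, called *tiles*. An edge is *short* if its length is at most $\kappa$, and *long* otherwise. A vertex $(v,t)$ is an *anchor* if $t^{-\gamma}>\kappa^{\epsilon_0}$, or if a path of short edges joins it to the complement of $B(v,\sigma)$. Being an anchor depends only on the marked graph induced on $B(v,2\sigma)$. All vertices of $\mathcal B$ are anchors.

**Lemma 2.2.** Let $A=2b_0+5d$. There is a constant $J$ such that, with probability at least $1-Cn^{-A}$, the following hold in $3V$.

(R1) Every tile contains at most $2\sigma^d$ vertices.

(R2) $|y^*-y|\le\sigma$ for all $y$, and $\mathrm d(\mathbf u,\mathbf v)\le C|u-v|+\tau$ for all anchors $\mathbf u,\mathbf v$.

(R3) There are no $J$ vertex-disjoint long edges that all have an endpoint in the same tile.

(R4) No path of non-anchors contains $J$ long edges.

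Call this event $\mathcal R$. On $\mathcal R$ we have $D(y,z)\le C(|y-z|+\tau)$ for $y,z\in2V$.

Cutting a path at its anchors decomposes it into *bridges*. On $\mathcal R$, a bridge in $2V$ consists of at most $J+1$ long edges and at most $J+2$ runs of short edges, each of diameter at most $2\sigma$. By (R1) it has at most $\tau$ edges.

Consequently there is $C_1$ such that on $\mathcal R$, for $\tau\le y\le n$ and $|a|\le n^2$,
$$\text{if a path from $\mathbf a$ leaves $B(a,C_1y)$ using only edges of length at most $y$, then }\ \mathrm d(\mathbf a,a^*)\le Cy.\tag{2.5}$$
Indeed, the first bridge of such a path ends at an anchor in this ball, and (R2) applies.

Take $y=\sqrt n$ and use (2.2). With probability tending to one, every vertex $\mathbf a$ in $B(0,\sqrt n)$ that has an infinite component satisfies
$$\mathrm d(\mathbf a,0^*)\le C\sqrt n.\tag{2.6}$$
In particular the infinite component $\mathcal C_\infty$ is unique.

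### 2.3 Repairing a path

Let $x=ne_1$, and fix $C'\ge2\mu$ such that $D(0,x)\le C'n$ on $\mathcal R$. Let $\mathcal P$ be the set of paths in $V$ from $B(0,\sigma)$ to $B(x,\sigma)$ with at most $C'n$ edges. A path of this length that starts in $B(0,\sigma)$ and leaves $V$ needs an edge longer than $n^{b_0-2}$. So, by (2.2),
$$\mathbb P(\mathcal R\text{ holds and }\mathcal P\text{ contains all geodesics from $0^*$ to $x^*$})\ge1-Cn^{d-\alpha}.\tag{2.7}$$

For $L\ge1$ put $\psi_L(w)=w\wedge(w^2/L)$. Writing $|e|$ for the Euclidean length of an edge, define
$$W_L(\pi)=\frac{\tau^4n}{L}+\sum_{e\in\pi}\psi_L(|e|).$$

Enumerate the tiles and the vertices in each tile. Let $\omega_Q$ consist of the vertices in the tile $Q$, together with the uniform variables for all index pairs with one index in $Q$ and the other in $Q$ or a later tile. The $\omega_Q$ are independent. The graph induced on a union of tiles depends only on their coordinates.

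**Lemma 2.3 (Repair lemma).** There is $C_2$ with the following property. Let $L\ge1$ and $k\ge0$, and let $\mathcal U\subset V^k$ be a nonempty Borel set. With $u_0=0$ and $u_{k+1}=x$, put
$$F=\inf_{(u_1,\dots,u_k)\in\mathcal U}\ \sum_{i=0}^kD(u_i,u_{i+1}).$$
Let $H$ be the minimum of $|\pi|+C_2W_L(\pi)$ over all $\pi\in\mathcal P$ that visit, in this order, vertices at locations $(u_1,\dots,u_k)\in\mathcal U$, at most two of them in any tile. Set $H=\infty$ if there is no such path. Let $E$ be an event depending on the coordinates of at most $2k$ tiles, and put $Y=\mathbb E[1_{\mathcal R\cap E}\,e^{-H/L}]$. Then, for all real $a$,
$$\mathbb P(\mathcal R,\,F\ge a)\,Y\le C^{k+1}\,\mathbb P(E)\,e^{-a/L},\tag{2.8}$$
$$Y\le C^{k+1}\,\mathbb P(E)\,e^{-\mathbb EF/L}.\tag{2.9}$$

*Proof.* Let $\omega\in\mathcal R$, and let $\pi$ attain $H(\omega)<\infty$. For a bridge $\mathfrak b$ of $\pi$, let $s(\mathfrak b)$ be $\tau$ plus the total length of its long edges. Let $S(\mathfrak b)$ be the set of tiles within distance $2\sigma$ of one of its vertices. The diameter of $\mathfrak b$ is at most $Cs(\mathfrak b)$, and $|S(\mathfrak b)|\le C$. With a large constant $C$, put
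$$w_Q=C\sum_{\mathfrak b:\ Q\in S(\mathfrak b)}s(\mathfrak b).$$

By (R1), at most $\tau$ bridges contribute to $w_Q$. A contributing bridge that contains a long edge has such an edge with an endpoint within distance $4\sigma$ of $Q$. By (R3) there are boundedly many such bridges. Thus $w_Q$ is at most $C\tau^2$ plus a constant times the sum of boundedly many edge lengths.

Each edge occurs in boundedly many of these sums, and at most $Cn$ of the $w_Q$ are nonzero. Since $\psi_L(jw)\le j^2\psi_L(w)$ for $j\ge1$, we get
$$\sum_Q\psi_L(w_Q)\le CW_L(\pi).\tag{2.10}$$

Now let $\omega'\in\mathcal R$, with pseudometric $D'$. Call $\mathfrak b$ *intact* if $\omega'=\omega$ on $S(\mathfrak b)$. An intact bridge is present in $\omega'$, and those of its endpoints that are anchors in $\omega$ remain anchors.

Split the part of $\pi$ between $u_i$ and $u_{i+1}$ into pieces of three kinds:

1. maximal runs of complete intact bridges between anchors;
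2. bridges that are not intact;
3. at most two remaining pieces of bridges, one at each end.

By (R2), the $D'$-distance across a piece of the first kind is at most its number of edges plus $C\tau$. Across any other piece it is at most $Cs(\mathfrak b)$. Writing $Q(u)$ for the tile containing $u$, we obtain
$$F(\omega')\le|\pi|+\sum_{Q:\ \omega_Q\ne\omega'_Q}w_Q+\sum_{i=0}^{k+1}w_{Q(u_i)}.$$

Let $S$ be the set of tiles on which $E$ depends. For the tiles in $S$ and the tiles $Q(u_i)$ use $w\le L+\psi_L(w)$. For tiles with $w_Q>L$ use $w=\psi_L(w)$. With (2.10) this gives
$$F(\omega')\le|\pi|+CW_L(\pi)+C(k+1)L+\sum_{Q\notin S,\ w_Q\le L}w_Q\,1\{\omega_Q\ne\omega'_Q\}.\tag{2.11}$$

Talagrand's inequality [29, Theorem 4.1.1] states that on a product space $\mathbb E\,e^{d_T(\cdot,\mathcal A)^2/4}\le1/\mathbb P(\mathcal A)$, where
$$d_T(\omega,\mathcal A)=\sup_{\|v\|_2=1}\ \inf_{\omega'\in\mathcal A}\ \sum_Qv_Q1\{\omega_Q\ne\omega'_Q\}.$$
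We apply it to the finitely many tiles outside $S$ that meet $2V$. For $\mathcal A$ we take the projection of $\mathcal R\cap\{F\ge a\}$ to these coordinates; by inner regularity this set may be assumed compact.

For a suitable $\omega'\in\mathcal R\cap\{F\ge a\}$, the last sum in (2.11) is at most
$$d_T\Big(\sum_{w_Q\le L}w_Q^2\Big)^{1/2}\le\sum_Q\psi_L(w_Q)+\frac L4d_T^2 .$$
So for large $C_2$ we have $a\le H+C(k+1)L+Ld_T^2/4$ on $\mathcal R$. Since $d_T$ is independent of $E$, (2.8) follows.

By (2.8), given $\mathcal R$ the variable $F/L$ is stochastically dominated by $\log(C^{k+1}\mathbb P(E)/Y)$ plus a standard exponential variable. Moreover $\mathbb E[F\mid\mathcal R]\ge\mathbb EF-C(k+1)$, by (2.3) and $A\ge2b_0$. This gives (2.9). ∎

### 2.4 Counting long edges

Let $N_\ell(\pi)$ be the number of edges of $\pi$ with length in $(\ell,2\ell]$. The next lemma says that a path cannot gain much from a reward $L$ for each such edge.

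**Lemma 2.4.** Let $\tau\le\ell\le L$ with $L^d\le c\ell^\alpha$, and put $\nu=\ell^{-\alpha}L^d(1\vee n/L)^{(d+1)/2}$. For every $t$, the probability that $\mathcal R$ holds and some $\pi\in\mathcal P$ satisfies
$$N_\ell(\pi)\ge1,\qquad|\pi|+C_2W_L(\pi)\le\mu n+L\big(N_\ell(\pi)-t\big)$$
is at most $C\nu\exp(C\nu^{2/(d+1)}-t)$.

*Proof.* By (R3), at most $2J$ long edges of $\pi$ have an endpoint in a given tile. We can therefore select $k\ge N_\ell(\pi)/(4J)$ of the edges counted by $N_\ell(\pi)$ whose $2k$ endpoints lie in distinct tiles.

Record the tiles $Q_1,\dots,Q_k$ of their owners, in the order of $\pi$. If the $i$th owner has a mark with $\Lambda_\ell<1$, record also the tile $Q_i'$ of the other endpoint. For a given record, let $E$ be the event that for every $i$:

- if there is no $Q_i'$, then $Q_i$ contains a vertex with $\Lambda_\ell\ge1$;
- otherwise, $Q_i$ contains a vertex with $\Lambda_\ell<1$ that owns an edge longer than $\ell$ into $Q_i'$.

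These $k$ requirements are independent. By (1.1), the sum of $\mathbb P(E)$ over all records with given $Q_1,\dots,Q_k$ is at most $(C\sigma^d\ell^{-\alpha})^k$.

Apply Lemma 2.3 with $\mathcal U=\prod_i(Q_i\cap V)$. Let $z_i$ be the centre of $Q_i$, and put $z_0=0$, $z_{k+1}=x$. By (2.3) and $g\ge0$,
$$\mathbb EF\ge\mu\sum_i|z_{i+1}-z_i|-C(k+1)\sigma .$$
For the record of $\pi$ we have $H\le\mu n+L(4Jk-t)$. Use Markov's inequality and (2.9), and replace sums over tiles by integrals, which is possible as $\sigma\le L$. The probability in question is then at most
$$e^{-t}\sum_{k\ge1}(C\ell^{-\alpha})^k\int\exp\Big(-\frac\mu L\Big(\sum_{i=0}^k|z_{i+1}-z_i|-n\Big)\Big)\,dz_1\cdots dz_k .$$

For $\varepsilon\in(0,1]$ and $y_i=z_{i+1}-z_i$ we have
$$\sum_i|y_i|-n=\sum_i\big(|y_i|-(1-\varepsilon)y_i\cdot e_1\big)-\varepsilon n.$$
Drop the nonnegative term $i=k$. In polar coordinates,
$$\int_{\mathbb R^d} e^{-\frac\mu L(|y|-(1-\varepsilon)y\cdot e_1)}dy\le CL^d\int_0^\pi\frac{\phi^{d-2}}{(\varepsilon+\phi^2)^d}\,d\phi\le CL^d\varepsilon^{-(d+1)/2}.$$
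Hence the probability is at most
$$e^{-t+\mu\varepsilon n/L}\sum_{k\ge1}\big(C\ell^{-\alpha}L^d\varepsilon^{-(d+1)/2}\big)^k .$$
Choose $\varepsilon=(1\wedge L/n)\vee(2C\ell^{-\alpha}L^d)^{2/(d+1)}$, which is at most one. The ratio of the series is then at most $\frac12\wedge C\nu$, and $\varepsilon n/L\le1+C\nu^{2/(d+1)}$. ∎

For $L\ge n^\chi$ and $\pi\in\mathcal P$ define
$$f_L(\ell)=L^{1/\chi}\ell^{-\beta}+\tau^4n\,\ell^{-\beta'},\qquad\Theta=\max_{\ell\in2^{\mathbb Z}}\frac{\ell N_\ell(\pi)}{f_L(\ell)} .$$
Since $0<\beta<\beta'<1$, we have $\sum_\ell f_L(\ell)(1\wedge\ell/L')\le Cf_L(L')$, where the sum is over dyadic $\ell$. Therefore
$$W_{L'}(\pi)\le C(1\vee\Theta)f_L(L')\qquad\text{for all }L'\ge1.\tag{2.12}$$

Call $\pi$ *$L$-balanced* if $\Theta\le1$. By (2.4), $f_L(L)\le2L$. So an $L$-balanced path has $W_L(\pi)\le CL$, and in particular has no edge longer than $CL$.

**Lemma 2.5.** There are $\lambda_0\ge1$ and $c_1>0$ with the following property. Let $L=\lambda n^\chi$ with $\lambda_0\le\lambda\le n$. The probability that $\mathcal R$ holds and $\mathcal P$ contains a path $\pi$ that is not $L$-balanced and satisfies the stated condition is at most:

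(a) $CB^\alpha(\lambda^{-q}+n^{d-\alpha})$, for the condition $|\pi|\le\mu n+BL$, where $1\le B\le\lambda^{c_1}$;

(b) $C((n^\chi/y)^q+n^{d-\alpha})$, for the condition $|\pi|\le\mu n-y$, where $\lambda=\lambda_0$ and $y>0$;

(c) $C\exp(-cn^{\epsilon})$, for the condition that $|\pi|\le\mu n+L$ and no edge of $\pi$ is longer than $n^{\chi-\epsilon}$, where $\lambda=\lambda_0$ and $\epsilon>0$.

*Proof.* In all cases $|\pi|\le\mu n+BL-y$, where $B=1$ in (b) and (c), and $y=0$ in (a) and (c).

Let $\ell$ attain $\Theta>1$, and write $N=N_\ell(\pi)$. From $\ell N\ge f_L(\ell)$ we get $N\ge(L/\ell)^{1/\chi}$. Together with $N\ge1$, this gives $\ell N\ge L$. We also get $C'n\ge N\ge\tau^4n\ell^{-1-\beta'}$, so that $\ell\ge\tau$. Finally, (2.12) gives $W_\ell(\pi)\le C\ell N$.

Let $L'$ be a large constant multiple of $B\ell$. Since $W_{L'}\le W_\ell$,
$$|\pi|+C_2W_{L'}(\pi)\le\mu n+\tfrac12L'N-y.$$
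So the event of Lemma 2.4 occurs for the pair $(\ell,L')$, with $t=\frac12(L/\ell)^{1/\chi}+y/L'$. The condition $(L')^d\le c\ell^\alpha$ holds if $c_1$ is small, because $\ell\ge\tau$.

If $L'>n$, then $\nu\le CB^d\ell^{d-\alpha}$ and $\nu\le1$. These values of $\ell$ contribute at most $CB^\alpha n^{d-\alpha}$ in total, and they do not occur in (c).

If $L'\le n$, then $\nu\le CB^{(d-1)/2}(n^\chi/\ell)^q$. Hence, for large $\lambda_0$,
$$C\nu^{2/(d+1)}\le CB\lambda^{-1/\chi}(L/\ell)^{1/\chi}\le\tfrac14(L/\ell)^{1/\chi}.$$
Such an $\ell$ contributes at most
$$CB^\alpha(n^\chi/\ell)^q\exp\Big(-\tfrac14(L/\ell)^{1/\chi}-\frac{cy}{B\ell}\Big).$$
Summing over dyadic $\ell$ gives the three bounds. ∎

We can now bound the lower tail. For all $n=|x|\ge1$ and $\lambda\ge1$,
$$\mathbb P\big(D(0,x)\le\mu n-\lambda n^\chi\big)\le C\lambda^{-q},\qquad\text{and hence}\qquad\mathbb E\big(D(0,x)-\mu n\big)_-\le Cn^\chi .\tag{2.13}$$
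To see this we may assume that $n$ is large and that $\lambda\le\mu n^{1-\chi}$. Then $n^{d-\alpha}\le C\lambda^{-q}$ by (2.1). By (2.7) it suffices to consider geodesics in $\mathcal P$ on the event $\mathcal R$. Those that are not $\lambda_0n^\chi$-balanced are covered by Lemma 2.5(b). For the others, (2.9) with $k=0$ gives the bound $Ce^{-\lambda/\lambda_0}$.

### 2.5 The mean distance

Define
$$K(n)=1\vee\max_{1\le r\le n}\frac{g(r)}{r^\chi}.$$
Then $K(n)\le Cn^{1-\chi}$, and subadditivity gives $K(2n)\le CK(n)$. Put
$$\hat D(y,z)=D(y,z)-\mu(z-y)\cdot e_1,\qquad\Gamma_s=[-s,s]\times[-s^\xi,s^\xi]^{d-1}.$$
Note that $\hat D$ satisfies the triangle inequality.

**Lemma 2.6.** For $n=|x|\ge1$, $t\ge0$ and $s\ge2$,
$$\mathbb P\big(D(0,x)\ge\mu n+tK(n)n^\chi\big)\le Ce^{-ct}+Cn^{-A},\qquad\big\|(D(0,x)-\mu n)_+\big\|_{2d}\le CK(n)n^\chi,\tag{2.14}$$
$$\Big\|\sup_{u\in\Gamma_s}\hat D(u,4se_1)_+\Big\|_{2d}\le CK(s)s^\chi .\tag{2.15}$$
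By reflection, (2.15) also holds for $\hat D(-4se_1,u)$.

*Proof.* Bounded $n$ are covered by (2.3), so let $n$ be large. By (2.13), $\mathbb E(D(0,x)-\mu n)_+\le CK(n)n^\chi$.

Let $L$ be a large constant multiple of $K(n)n^\chi$. Use Markov's inequality, (2.7) and Lemma 2.5(a) with $B=1$. They show that, with probability at least $\frac12$, the event $\mathcal R$ holds and $\mathcal P$ contains an $L$-balanced path with at most $\mu n+L$ edges.

So in Lemma 2.3 with $k=0$ we have $Y\ge ce^{-\mu n/L}$, and (2.8) gives the first bound in (2.14). The second follows by integration, using (2.3) on $\mathcal R^c$.

For (2.15), put $s_j=2^{-j}s$ for those $j\ge0$ with $s_j\ge2$. Let $v_0=0$. For $j\ge1$ let $v_j$ be a point of $s_j\mathbb Z\times(s_j^\xi\mathbb Z)^{d-1}$ closest to $u$. Put $y_j=v_j+4s_je_1$.

The vector $y=y_j-y_{j+1}$ has first coordinate in $[s_j/2,4s_j]$ and transversal part at most $Cs_j^\xi$. Hence $|y|-y\cdot e_1\le Cs_j^\chi$, and (2.14) gives
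$$\|\hat D(y_{j+1},y_j)_+\|_{2d}\le CK(s)s_j^\chi.$$
As $u$ ranges over $\Gamma_s$, there are at most $C2^{jd}$ pairs $(y_j,y_{j+1})$. The maximum over these pairs therefore has norm at most $CK(s)2^{j/2}s_j^\chi$. These bounds sum to $CK(s)s^\chi$, because $\chi>\frac12$. By (2.3), the step from $u$ to the last $y_j$ contributes at most $Cs^{1/2}$. ∎

**Lemma 2.7.** The function $K$ is bounded.

*Proof.* Call $n$ a *record* if $g(n)=K(n)n^\chi$. We claim that for every record $n$ with $K=K(n)$ large enough there is $N\in[n,2n]$ with
$$g(N)\ge2(1-CK^{-c})\,g(n).\tag{2.16}$$

Assume this for the moment. Let $n'\le N$ be a record with $K(n')=K(N)$. Since $\chi<1$, we get $K(n')\ge\vartheta K$ for a constant $\vartheta>1$. Moreover,
$$\frac{g(n')}{n'}\ge\frac{g(N)}N\ge(1-CK^{-c})\frac{g(n)}n.$$
If $K$ were unbounded, iteration would give records tending to infinity along which $g(n)/n$ stays bounded away from zero. This contradicts $g(r)=o(r)$.

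To prove (2.16), fix $0<c_2\le c_1$ with $c_2\alpha\le q-1$. Define $\lambda$ by $\lambda^{1+c_2}=2K$, and set
$$\varepsilon=\sqrt{\lambda/K},\qquad s=\varepsilon n,\qquad r=n-4s,\qquad N=2r,\qquad L=\lambda N^\chi .$$
Then $\varepsilon\le CK^{-c}$ and $L\le2\varepsilon^2g(n)\le C\varepsilon s$. We use Sections 2.2–2.4 with $N$ in place of $n$ and $x=Ne_1$.

Let $\pi$ be a geodesic from $0^*$ to $x^*$. We bound $\Delta=|\pi|-\mu N$ from below, and may suppose that $\Delta\le2g(n)\le\lambda^{c_2}L$. Note that $N^{d-\alpha}\le CK^{-q}$. By (2.7) and Lemma 2.5(a), outside an event of probability $C/\lambda$, the event $\mathcal R$ holds and $\pi\in\mathcal P$ is $L$-balanced.

Let $u$ be the last vertex of $\pi$ before it first leaves $B(0,r)$. Let $v$ be its first vertex after its last visit to the complement of $B(x,r)$. Then $u$ precedes $v$, and both lie within distance $CL$ of the respective spheres.

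*Step 1: $u$ and $v$ are close to the axis.* Let $a=(N/2,jN^\xi)$ with $j\in\mathbb Z^{d-1}$ and $|j|N^\xi\le2N$. Apply Lemma 2.3 with $k=1$ and $\mathcal U=a+\Gamma_N$. The triangle inequality and (2.15) give
$$\mathbb EF-\mu N\ge\mathbb E\hat D(0,a+4Ne_1)+\mathbb E\hat D(a-4Ne_1,x)-CKN^\chi\ge(c|j|^2-CK)N^\chi .$$
Our path satisfies $|\pi|+C_2W_{KN^\chi}(\pi)\le\mu N+CKN^\chi$. By (2.9), with $KN^\chi$ in the role of $L$, it visits $a+\Gamma_N$ with probability at most $Ce^{-c|j|^2/K}$.

Sum over $|j|\ge K$. Outside a further event of probability $C/K$, both $u$ and $v$ lie within distance $CKN^\xi$ of the axis.

*Step 2: both halves are long.* The possible positions of $u$ can now be covered by $K^C$ sets of the form
$$\Sigma=\{y:\ r-CL\le|y|\le r,\ \angle(y,e)\le s^\xi/n\},\qquad|e|=1.$$
After a rotation taking $e$ to $e_1$, the set $\Sigma$ lies in $re_1+\Gamma_s$, and its points have first coordinate at least $r-CL$. Since $r+4s=n$, the bound (2.15) gives
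$$\mathbb E\inf_{y\in\Sigma}D(0,y)\ge m(n)-\mu(4s+CL)-CKs^\chi\ge\mu r+(1-C\varepsilon^\chi)g(n).$$

The same holds for the corresponding sets $\Sigma'$ that cover the positions of $v$. For $k=2$ and $\mathcal U=\Sigma\times\Sigma'$ we thus have
$$\mathbb EF\ge\mu N+2(1-C\varepsilon^\chi)g(n).$$
By (2.9) and a union bound, $H\ge\mathbb EF-L/\varepsilon$ holds for all these pairs, outside an event of probability $K^Ce^{-1/\varepsilon}$.

Altogether, $\Delta\ge2(1-CK^{-c})g(n)$ with probability at least $1-CK^{-c}$. By (2.13), $\mathbb E\Delta_-\le Cg(n)/K$. Taking expectations gives (2.16). ∎

### 2.6 Uniform bounds

From now on we use Lemma 2.6 with $K\le C$.

*Proof of Proposition 2.1.* Part (i) follows from (2.1) and (2.2).

For (ii), take $x=ne_1$. Cover $B(0,\rho)$ and $B(x,\rho)$ by $C\lambda^{(d-1)/2}$ translates of $\Gamma_{n/10}$ whose centres have first coordinate $0$ or $n$. Apply (2.15) to each translate, in both directions. Then apply (2.14) between the two reference points of each translate and the points $-x$, $x/2$, $2x$.

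Outside an event of probability $C\lambda^{(d-1)/2-2d}\le C\lambda^{-q}$, we obtain
$$\hat D(-x,a),\ \ \hat D(a,x/2),\ \ \hat D(x/2,b),\ \ \hat D(b,2x)\ \le\ C\lambda n^\chi$$
for all $a\in B(0,\rho)$ and $b\in B(x,\rho)$. Hence
$$\hat D(-x,2x)-C\lambda n^\chi\le\hat D(a,b)\le C\lambda n^\chi.$$
The left side is bounded below by (2.13). Also $0\le|b-a|-(b-a)\cdot e_1\le C\lambda n^\chi$.

Finally, (i) and (2.5) with $y=\lambda n^\chi$ allow us to replace $D(a,b)$ by $\mathrm d(\mathbf a,\mathbf b)$. ∎

We also need a cruder bound that holds in all directions at once.

**Lemma 2.8.** There is $\zeta\in(0,1)$ such that the following holds with probability at least $1-CN^{-\zeta}$. No edge longer than $N^{1-\zeta}$ has an endpoint in $B(0,5N)$, and
$$\big|\mathrm d(\mathbf a,\mathbf b)-\mu|a-b|\big|\le CN^{1-\zeta}\qquad\text{for all }\mathbf a,\mathbf b\in\mathcal C_\infty\text{ in }B(0,4N).$$

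*Proof.* By (2.2), the first statement fails with probability at most $CN^{d-\alpha(1-\zeta)}$.

There are at most $CN^{2d\zeta}$ pairs $y,z$ in $N^{1-\zeta}\mathbb Z^d\cap B(0,5N)$. By (2.13) and (2.14), each has $|D(y,z)-\mu|y-z||>N^{1-\zeta}$ with probability at most $CN^{-q(1-\zeta-\chi)}$. Take $\zeta$ small, and pass from lattice points to vertices by (R2) and (2.5). ∎

## 3. Proof of coalescence

### 3.1 Geodesics are straight

The arguments of this subsection follow Newman [26]. For a geodesic starting in $B(0,N)$, let $a_N$ be the location of its first vertex outside $B(0,N)$. We use the elementary inequality
$$|a|+|z-a|-|z|\ge cN\,\angle(a,z)^2\qquad\text{if }N\le|a|\le\tfrac32N\text{ and }2N\le|z|\le4N .\tag{3.1}$$

*Proof of Theorem 1.1(a).* Almost surely the conclusion of Lemma 2.8 holds for all large dyadic $N$. Consider a geodesic in $\mathcal C_\infty$ from a given vertex $\mathbf o$, and a vertex $\mathbf z$ on it with $2N\le|z|\le4N$.

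Graph distances add along the geodesic. So for large $N$, Lemma 2.8 and (3.1) give $\angle(a_N,z)\le CN^{-\zeta/2}$. This applies in particular to $z=a_{2N}$. Summing over dyadic scales, we get for all large dyadic $N$, uniformly over geodesics from $\mathbf o$,
$$\angle(a_N,z)\le CN^{-\zeta/2}\quad\text{for every vertex $\mathbf z$ of the geodesic with }|z|\ge2N.\tag{3.2}$$
Hence every ray has a direction.

Now let $\mathbf z_k\in\mathcal C_\infty$ tend to infinity with $z_k/|z_k|\to e$. By (R2) and the Borel–Cantelli lemma, such sequences exist for all $e$. The graph is locally finite, so any sequence of geodesics from $\mathbf o$ to $\mathbf z_k$ has a subsequence that converges to a ray. By (3.2), every such limit has direction $e$. ∎

For a fixed direction we need the exact order of the deviation from the axis. We call a ray with direction $e_1$ an *$e_1$-ray*.

**Lemma 3.1.** There is $h$ such that, for all large $n$, with probability at least $0.9$ every $e_1$-ray starting in $B(0,\sqrt n)$ satisfies $\angle(a_n,e_1)\le hn^{\xi-1}$.

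*Proof.* Let $\theta=1/(4d)$. For large $N$ and $1\le k\le8N^{1-\xi}$, put $\lambda=k^{2-2\theta}$. Consider the cap of directions within angle $kN^{\xi-1}$ of $e_1$. Choose in it a net of mesh $\frac1{10}\sqrt\lambda N^{\xi-1}$, with at most $Ck^{\theta(d-1)}$ points.

Let $S(N,k)$ be the event that the conclusions of Proposition 2.1 hold for all pairs of points
$$(0,Ne'),\qquad(0,2Ne''),\qquad(Ne',2Ne''),$$
with $e',e''$ in the net. Since $q>\frac32$,
$$\mathbb P(S(N,k)^c)\le Ck^{2\theta(d-1)}\lambda^{-q}\le C/k.$$

Suppose that $S(N,k)$ holds, and consider a ray from $B(0,\sqrt N)$ for which $a_N$ and $a_{2N}$ have directions in the cap. By part (i) of the proposition, the edges leading to these two vertices have length at most $\lambda N^\chi$. So the vertices lie within distance $\sqrt\lambda N^\xi$ of points $Ne'$ and $2Ne''$, respectively. Part (ii) and (3.1) then give
$$\angle(a_N,a_{2N})\le Ck^{1-\theta}N^{\xi-1}.\tag{3.3}$$

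Choose a constant $h_0$ so large that, with probability at least $0.9$, the events $S(2^jn,k)$ hold for all $j\ge0$ and all dyadic $k$ with $h_02^{j(1-\xi)}\le k\le8(2^jn)^{1-\xi}$.

Take an $e_1$-ray from $B(0,\sqrt n)$, and put
$$\phi_j=\angle(a_{2^jn},e_1),\qquad\Phi=h_0n^{\xi-1}\vee\sup_j\phi_j.$$
For $N=2^jn$, apply (3.3) with a dyadic $k\in[\Phi N^{1-\xi},2\Phi N^{1-\xi}]$. This gives
$$|\phi_j-\phi_{j+1}|\le C\Phi^{1-\theta}(2^jn)^{\theta(\xi-1)}.$$
Since $\phi_j\to0$, summation yields $\sup_j\phi_j\le C\Phi^{1-\theta}n^{\theta(\xi-1)}$. Hence $\Phi\le(h_0\vee C^{1/\theta})n^{\xi-1}$. ∎

### 3.2 One hub captures all rays

Let $\mathcal E_n$ be the event that both of the following hold.

- Some vertex outside $B(0,n/4)$ lies on every $e_1$-ray starting in $B(0,\sqrt n)$.
- There are $\mathbf a,\mathbf b\in\mathcal C_\infty$, within distance $\sqrt n$ of $0$ and $ne_1$ respectively, with $\mathrm d(\mathbf a,\mathbf b)\le\mu n-2n^\chi$.

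Events that quantify over all rays are complements of projections of Borel sets, and hence universally measurable.

**Proposition 3.1.** We have $\liminf_{n\to\infty}\mathbb P(\mathcal E_n)>0$.

*Proof.* Take $h$ from Lemma 3.1, enlarged if necessary, and put $\lambda=100h^2$. Let $\ell=C_3\lambda n^\chi$, where $C_3$ is a large constant. Let $Z$ be the set of points $u$ within distance $n^\xi$ of the first axis that satisfy $n/3\le u\cdot e_1\le2n/3$. By (2.1), $|Z|\ell^{-\alpha}$ is bounded away from zero.

Fix $s_0>0$ such that the vertices of $\mathcal C_\infty$ with mark above $s_0$ have positive density. For $u\in Z$, let $T_u$ be the event that all of the following hold:

1. the conclusion of Lemma 3.1;
2. the conclusions of Proposition 2.1 for the pairs $(0,ne_1)$, $(0,u)$ and $(u,ne_1)$;
3. $\mathcal C_\infty$ meets $B(0,\sqrt n)$, $B(ne_1,\sqrt n)$ and $B(u,R)$;
4. $B(u+2\ell e_1,\ell/2)$ contains at least $c\ell^d$ vertices of $\mathcal C_\infty$ with mark above $s_0$.

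We call the vertices in item 4 *targets*. If the constants $h$ and $R$ are large, then $\mathbb P(T_u)\ge\frac12$ for all large $n$. For item 4 this uses the ergodic theorem.

Let $\mathscr G^+$ be obtained by adding a vertex $\mathbf u=(u,t)$ with $t<s_0$. Suppose that $T_u$ holds for $\mathscr G$. Suppose also that $\mathbf u$ is joined to a vertex $\mathbf v\in\mathcal C_\infty$ in $B(u,R)$ and to a target $\mathbf v'$. We show that $\mathscr G^+$ then belongs to $\mathcal E_n$.

Let $\mathbf a,\mathbf b\in\mathcal C_\infty$ with $a\in B(0,\sqrt n)$ and $b\in B(ne_1,2hn^\xi)$. By item 2, and since $(v'-v)\cdot e_1\ge\ell$,
$$\mathrm d(\mathbf a,\mathbf b)\ge\mu(b-a)\cdot e_1-C\lambda n^\chi,$$
$$\mathrm d^+(\mathbf a,\mathbf b)\le\mathrm d(\mathbf a,\mathbf v)+2+\mathrm d(\mathbf v',\mathbf b)\le\mu(b-a)\cdot e_1-\mu\ell+C\lambda n^\chi .$$
For large $C_3$ this gives the second property in $\mathcal E_n$. It also gives $\mathrm d^+(\mathbf a,\mathbf b)<\mathrm d(\mathbf a,\mathbf b)$.

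Suppose that an $e_1$-ray of $\mathscr G^+$ from $B(0,\sqrt n)$ avoids $\mathbf u$. Then it is also an $e_1$-ray of $\mathscr G$. By item 1 and Proposition 2.1(i), it has $a_n\in B(ne_1,2hn^\xi)$. By the strict inequality just proved, its initial segment up to $a_n$ is not a shortest path in $\mathscr G^+$. This is a contradiction, so $\mathscr G^+\in\mathcal E_n$.

On $T_u$, the graph $\mathscr G$ has no $\ell$-hub in $Z$. Suppose, in addition, that $\mathbf u$ has no edge longer than $\ell$ to a vertex with smaller mark. Then $\mathbf u$ is the only $\ell$-hub of $\mathscr G^+$ in $Z$. This last requirement fails with probability at most $\int_0^1\Lambda_\ell(s)\,ds$, which tends to zero.

Given $\mathscr G$, our three requirements on the edges of $\mathbf u$ concern disjoint sets of pairs. On $T_u$, Assumption 1.1 shows that the two desired edges are present with conditional probability at least
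$$c\,\big(1\wedge\ell^d\varphi(t^\gamma(3\ell)^d/c_0)\big).$$
The integral of this expression over $t<s_0$ is at least $c\ell^{-\alpha}$. By Mecke's formula,
$$\mathbb P(\mathcal E_n)\ge\mathbb E\sum_{\mathbf u}1\{\mathcal E_n\text{ holds and $\mathbf u$ is the only $\ell$-hub in }Z\}\ge c|Z|\ell^{-\alpha}.\qquad∎$$

*Proof of Theorem 1.1(b) and (c).* By isotropy we may take $e=e_1$. By Proposition 3.1, with positive probability $\mathcal E_n$ occurs for infinitely many integers $n$. On this event the statement of (b) holds. That statement is translation invariant and the graph is ergodic, so it holds almost surely.

For (c), let $\mathbf u$ lie on all $e_1$-rays from $\mathbf x$ and from $\mathbf y$. Let $\mathbf z_k\in\mathcal C_\infty$ tend to infinity with $z_k/|z_k|\to e_1$. Suppose that for infinitely many $k$ some geodesic from $\mathbf x$ to $\mathbf z_k$ avoided $\mathbf u$. By the proof of (a), a subsequence would converge to an $e_1$-ray avoiding $\mathbf u$, which is impossible. The same holds for $\mathbf y$. Hence, for all large $k$,
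$$\mathrm d(\mathbf x,\mathbf z_k)-\mathrm d(\mathbf y,\mathbf z_k)=\mathrm d(\mathbf x,\mathbf u)-\mathrm d(\mathbf y,\mathbf u).\qquad∎$$

## 4. Proof of the absence of bigeodesics

### 4.1 Every long geodesic uses a long edge

We first show that paths without long edges are slower than the time constant, by an amount of the order of the fluctuations. Constants in this subsection may depend on $\epsilon$.

**Lemma 4.1.** There is $c_3>0$ such that, for every $\epsilon\in(0,\frac14)$ and large $n=|x|$, the following holds with probability at least $1-Cn^{-A}$. Every path from $B(0,\sigma)$ to $B(x,\sigma)$ that has no edge longer than $n^{\chi-\epsilon}$ has more than $\mu n+c_3n^\chi$ edges.

*Proof.* Take $x=ne_1$ and put $X=(D(0,x)-\mu n)/n^\chi$. Proposition 3.1 and (2.6), applied at both endpoints, give $\mathbb P(X\le-1)\ge c$. Since $\mathbb EX\ge0$, it follows that $\mathbb EX_+\ge c$.

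By (2.14), $\mathbb EX_+^2\le C$. The Paley–Zygmund inequality therefore gives $c_3\in(0,1)$ with
$$\mathbb P(\mathcal R,\ X\ge2c_3)\ge c_3.\tag{4.1}$$

A path $\pi$ violating the lemma belongs to $\mathcal P$. By Lemma 2.5(c) we may assume that it is $\lambda_0n^\chi$-balanced. Put $\epsilon'=\epsilon(1-\beta')/2$. Summing over dyadic $\ell\le n^{\chi-\epsilon}$ and using (2.4), we get
$$\tau^4n+\sum_{e\in\pi}|e|^2\le\tau^4n+C\sum_\ell\big(n\ell^{1-\beta}+\tau^4n\ell^{1-\beta'}\big)\le Cn^{2\chi-2\epsilon'} .$$

Hence $W_L(\pi)\le CL$ for $L=n^{\chi-\epsilon'}$. In Lemma 2.3 with $k=0$ this means that $H\le\mu n+c_3n^\chi+CL$. Apply (2.8) with $a=\mu n+2c_3n^\chi$ and use (4.1). The probability that this happens and $\mathcal R$ holds is at most $C\exp(-c_3n^{\epsilon'})$. ∎

**Lemma 4.2.** Let $\epsilon\in(0,\frac14)$. With probability tending to one, every geodesic that starts in $B(0,n)$ and ends on first leaving $B(0,2n)$ contains an edge longer than $\ell=n^{\chi-\epsilon}$.

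*Proof.* Put $r=n^{1-\epsilon/2}$ and $\epsilon''=\epsilon(1-\chi)/4$. Then $\ell\le(r/2)^{\chi-\epsilon/4}$ for large $n$.

Since $A\ge5d$, we can take union bounds in (2.14) and Lemma 4.1. With probability tending to one, $\mathcal R$ holds and all $z,z'\in\mathbb Z^d\cap B(0,3n)$ have the following two properties.

1. $D(z,z')\le\mu|z-z'|+n^{\chi+\epsilon''}$ if $|z-z'|\ge n/4$.
2. If $r/2\le|z-z'|\le2r$, every path from $B(z,d)$ to $B(z',d)$ with no edge longer than $\ell$ has at least $\mu|z-z'|+cr^\chi$ edges.

Suppose that some geodesic as in the statement has no edge longer than $\ell$. Starting from its first vertex $\mathbf a$, cut it each time it reaches distance $r$ from the previous cut point. Let $\mathbf b$ be the first cut point with $|a-b|\ge n/2$.

Between $\mathbf a$ and $\mathbf b$ there are at least $n/(4r)$ pieces. By property 2,
$$\mathrm d(\mathbf a,\mathbf b)\ge\mu|a-b|+c\,\frac nr\,r^\chi=\mu|a-b|+cn^{\chi+2\epsilon''}.$$

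On the other hand, (2.5) applies to this part of the geodesic at both ends, with $y=\ell$. Together with property 1 it gives
$$\mathrm d(\mathbf a,\mathbf b)\le D(a,b)+C\ell\le\mu|a-b|+2n^{\chi+\epsilon''}.$$
For large $n$ this is a contradiction. ∎

### 4.2 Counting pivotal vertices

We now compare the number of geodesics between hubs with the volume that bigeodesics would have to fill. Counting arguments of this kind were used in [3, 7]. We deal with ties by inserting a vertex that all the relevant geodesics must use.

*Proof of Theorem 1.2.* Suppose that a bigeodesic exists with positive probability. Then there is $R$ such that, with positive probability, some bigeodesic has four consecutive vertices $\mathbf v_0,\dots,\mathbf v_3$ in $B(0,R)$.

Fix a small $\epsilon>0$, and put
$$\ell=n^{\chi-\epsilon},\qquad M=n^{d+\epsilon}\ell^{-\alpha}.$$
Follow the bigeodesic backwards from $\mathbf v_0$ and forwards from $\mathbf v_3$. By Lemmas 4.2 and 2.8, outside an event of vanishing probability we meet $\ell$-hubs $\mathbf a$ and $\mathbf b$ in $B(0,3n)$, one on each side. They satisfy $\mathrm d(\mathbf a,\mathbf b)\le C_4n$ for a constant $C_4$.

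Add a vertex $\mathbf w$ at the origin, with a uniform mark. By Assumption 1.1, it is adjacent to both $\mathbf v_0$ and $\mathbf v_3$ with a conditional probability bounded below in terms of $R$ only. In that case the distance between $\mathbf a$ and $\mathbf b$ strictly decreases. So $\mathbf w$ lies on *every* geodesic between them in the enlarged graph.

Call a vertex $\mathbf w$ *special* if both of the following hold.

- There are two $\ell$-hubs in $B(w,3n)$, at graph distance at most $C_4n$, such that $\mathbf w$ lies on every geodesic between them.
- The ball $B(w,5n)$ contains at most $M$ $\ell$-hubs.

For the added vertex, the second property holds with probability tending to one. This follows from (1.1) and Markov's inequality, because $M\to\infty$ and the addition creates at most $1+\deg\mathbf w$ new hubs.

Thus the added vertex is special with probability bounded away from zero as $n\to\infty$. By Mecke's formula, the expected number of special vertices in $B(0,n)$ is at least $cn^d$.

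On the other hand, if there is any special vertex in $B(0,n)$, then $B(0,4n)$ contains at most $M$ $\ell$-hubs. Each pair of them accounts for at most $C_4n+1$ special vertices. Since $2\alpha\chi=d+1+(d-1)\chi$, the number of special vertices in $B(0,n)$ is therefore always at most
$$CnM^2=Cn^{\,d-(d-1)\chi+2(1+\alpha)\epsilon}.$$
For small $\epsilon$ this is $o(n^d)$, a contradiction. ∎

## Appendix A. Percolation estimates

*Proof of Lemma 2.1.* This is the static renormalisation of Antal and Pisztora [4]. Take $M$ large, and in particular larger than the range of $p_0$. Declare $z\in\mathbb Z^d$ open if the event of Assumption 1.2 holds around $2Mz$ and the box $2Mz+[-3M,3M]^d$ has at most $2(6M)^d$ vertices.

This field is finitely dependent, with marginals close to one. By [24] it dominates Bernoulli site percolation with a parameter close to one. Let $\mathcal W$ be the infinite cluster of the latter. We use the following standard properties of highly supercritical site percolation [4, 15].

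- Outside an event of probability $Ce^{-cr}$, every $*$-connected set of diameter at least $r$ containing the origin meets $\mathcal W$.
- Outside an event of probability $Ce^{-cr}$, any two sites of $\mathcal W$ in $B(0,r)$ are joined in $\mathcal W$ by at most $Cr$ steps.
- With probability at least $\frac12$, a given site on the boundary of a half-space starts an infinite open path in that half-space.

Each open site $z$ has a path of diameter at least $M$ in its inner box $2Mz+[-M,M]^d$. For neighbouring open sites, these paths are connected in a bounded number of steps. So the paths of the sites of $\mathcal W$ lie in one infinite component $\mathcal B$. Any path of $\mathscr G_0$ of large diameter through the inner box of a site of $\mathcal W$ is connected to them.

A path of $\mathscr G_0$ visits a $*$-connected set of inner boxes. The first property thus gives (i) and the uniqueness of $\mathcal B$.

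The first property also shows that, outside an event of superpolynomially small probability, each vertex of $\mathcal B$ in $B(0,r)$ reaches the path of a site of $\mathcal W$ within Euclidean distance $r^{1/(2d)}$. By the Poisson tail bound this takes at most $r$ steps. The second property now gives (ii), and the third gives the last statement. ∎

*Proof of Lemma 2.2.* The region $3V$ has polynomial volume, and $\kappa$ is a power of $n$. Property (R1) follows from the Poisson tail bound.

**(R3).** Given $J$ such edges, record for each its dyadic length class $(\ell,2\ell]$, with $\ell=2^i\kappa$, and its owner. The owner lies within distance $2\ell$ of the tile. Record the other endpoint as well if the owner has $\Lambda_\ell<1$. All recorded vertices are distinct. By (1.1), the expected number of records for one tile is at most
$$\Big(\sum_\ell C(\sigma+\ell)^d\ell^{-\alpha}\Big)^J\le(C\sigma^d\kappa^{-\alpha})^J .$$

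**(R4).** Non-anchors have $t^{-\gamma}\le\kappa^{\epsilon_0}$. If $\delta=\infty$, there are no long edges between such vertices. Otherwise, each has in expectation at most $C\kappa^{\epsilon_0\delta-\alpha}$ long edges to other such vertices.

Along a path of non-anchors, each long edge starts at the end of the previous one or within distance $\sigma$ of it. The expected number of chains of $J$ long edges starting in a given tile is therefore at most $(C\sigma^d\kappa^{\epsilon_0\delta-\alpha})^J$.

Since $\alpha>d$, we can choose $\epsilon_0$ so that the bases of both $J$th powers are at most $\kappa^{-\epsilon_0}$ for large $n$. A large $J$ then gives (R3) and (R4).

**(R2).** Apply Lemma 2.1 around all integer points of $4V$, at all radii $2^i\kappa$ with $i\ge0$. This gives the bound on $|y^*-y|$, and the bound on distances between vertices of $\mathcal B$. It also shows that $\mathcal B$ contains all paths of $\mathscr G_0$ in this region that have diameter at least $\kappa$.

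It remains to join each anchor $\mathbf v$ to $\mathcal B$ by a path inside $B(v,\sigma)$. By (R1), such a path has at most $C\sigma^d$ edges. By Mecke's formula, it suffices to show that this fails with superpolynomially small probability for an anchor added at the origin.

Suppose first that $t^{-\gamma}>\kappa^{\epsilon_0}$. Then $\mathbf v$ is joined, independently and with probability at least $c_0$, to each vertex within distance $c\kappa^{\epsilon_0/d}$. By Lemma 2.1(i) and the bounded range of $p_0$, this ball contains at least $c\kappa^{\epsilon_0/d}$ vertices of $\mathcal B$, outside an event of superpolynomially small probability. This settles the first kind of anchor.

For the second kind we explore in layers, as in [15, Section 7.4]. Put $B_i=B(0,3i\kappa)$. Call a vertex $\mathbf y\notin B_i$ within distance $\kappa$ of $B_i$ *linked* if short edges inside $B_{i+1}\setminus B_i$ join it to a path of $\mathscr G_0$ of diameter at least $\kappa$ in this layer.

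We claim that an added vertex $\mathbf y$ is linked with probability at least $c$, whatever its location and mark. The outward half of the ball $B(y,2\kappa)$ lies in the layer. By Lemma 2.1 and isotropy, with probability at least $\frac12$ this half-ball contains a suitable path starting in $B(y,C)$.

Superpose an independent unit Poisson process on the outward half of $B(y,C)$. Since $p\ge c_0$ at distances up to $c_0^{1/d}$, the new points join $\mathbf y$ to this path with probability bounded below. The law of the superposed configuration has a density with bounded second moment with respect to the original law. The claim follows by the Cauchy–Schwarz inequality.

Now condition on the graph induced on $B_i$. Consider the set of vertices that can be reached from $\mathbf v$ by short edges inside $B_i$. Let $Z_i$ be the number of vertices outside $B_i$ with a short edge to this set, and let $Z_i'$ be the number of those that are linked.

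The variable $Z_i$ is Poisson, with some mean $z$. By Mecke's formula, $Z_i'$ has mean at least $cz$. Its second moment is at most $z+z^2$. Hence, conditionally,
$$\mathbb P(Z_i'\ge1)\ge\frac{c^2z}{1+z}\ge\frac{c^2}2\,\mathbb P(Z_i\ge1).$$
So the event $\{Z_i\ge1,\ Z_i'=0\}$ has conditional probability at most $1-c^2/2$. It is determined by the graph induced on $B_{i+1}$.

If short edges join $\mathbf v$ to the complement of $B(0,\sigma)$, then $Z_i\ge1$ whenever $B_{i+1}\subset B(0,\sigma)$. There are at least $c\kappa^{\epsilon_0}$ such indices $i$. The probability that this happens while all the corresponding $Z_i'$ vanish is at most $\exp(-c\kappa^{\epsilon_0})$. If some $Z_i'$ is positive, then $\mathbf v$ is joined to $\mathcal B$ inside $B(0,\sigma)$. ∎
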